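\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\RR{\mathbb{R}}
\newcommand\XX{\mathcal{X}}
\newcommand\DD{\mathcal{D}}
\newcommand\MM{\mathcal{M}}
\newcommand\NN{\mathcal{N}}
\newcommand\uD{\underline{D}}
\newcommand\uw{\underline{w}}
\newcommand\ee{\mathbf{e}}
\newcommand\nn{\mathsf{n}}

\title[Threshold dynamics for Ellis--Bronnikov wormholes]{Threshold dynamics for the Ellis--Bronnikov wormholes in spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically symmetric solutions of the Einstein equations with a ghost scalar field near the Ellis--Bronnikov wormholes, which have one unstable mode. We prove that the data whose developments stay close to the wormhole, up to scaling, form a Lipschitz hypersurface, and we determine the asymptotic behavior of these developments. If the wormhole has nonzero mass, they converge in the energy space to a rescaled copy of it. For the massless Ellis wormhole this fails in general. Under a decay assumption on the data, the radius of the throat converges if the final Bondi mass $M$ vanishes, and otherwise it grows like $(3\pi M^2\tau/4)^{1/3}$ in Bondi time $\tau$.

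The proof uses a nonlinear Darboux transformation which annihilates the static solutions, a flux estimate for the transformed variables, and the second variation of the Bondi masses.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
Consider the Einstein equations with a massless ghost scalar field,
\[
\operatorname{Ric}(g)=-2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0 .
\]
In spherical symmetry, with $g=-4e^{2\sigma}du\,dv+r^2g_{\mathbb S^2}$, they consist of the wave equations
\begin{equation}\label{wave}
(r^2)_{uv}=-2e^{2\sigma},\qquad (r\phi)_{uv}=\phi\, r_{uv},\qquad \sigma_{uv}=\phi_u\phi_v-\frac{r_{uv}}r
\end{equation}
and of the constraints, which are propagated by \eqref{wave},
\begin{equation}\label{constr}
(e^{-2\sigma}r_u)_u=e^{-2\sigma}r\phi_u^2,\qquad (e^{-2\sigma}r_v)_v=e^{-2\sigma}r\phi_v^2 .
\end{equation}
The Hawking mass $m$ is defined by $F:=1-2m/r=-e^{-2\sigma}r_ur_v$. We write $t=u+v$, $x=v-u$.

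The \emph{Ellis--Bronnikov wormhole} \cite{Br,El} with parameter $\mu\in(-1,1)$ and throat radius $1$ is the static solution $(r,\phi,e^\sigma)=(r_\mu,\phi_\mu,N)$, where
\[
\Delta=s^2+2\mu s+1,\quad \phi_\mu=\int_0^s\frac{ds}{\Delta},\quad N=e^{\mu\phi_\mu},\quad r_\mu=\frac{\sqrt\Delta}N,\quad x=\int_0^s\frac{ds}{N^2}.
\]
Here $s\in\RR$ is an affine parameter on radial light rays. We denote by $\phi_\pm=\phi_\pm(\mu)$ and $N_\pm=N_\pm(\mu)$ the limits of $\phi_\mu$ and $N$ at the two asymptotically flat ends $s\to\pm\infty$. The masses of these ends are $\pm\mu/N_\pm$, and
\begin{equation}\label{jump}
\phi_+-\phi_-=\frac{\pi}{\sqrt{1-\mu^2}}.
\end{equation}
The massless case $\mu=0$ is the \emph{Ellis wormhole}, the opening example of Morris and Thorne \cite{MT}. Other solutions are obtained by scaling and by adding a constant to $\phi$.

We pose data on two light cones issued from one sphere. Let $p$ be a point where $r_u=0$, let $b=r(p)$, and let $\nn_+,\nn_-$ be future null vectors at $p$, along $\partial_v$ and $\partial_u$, with $g(\nn_+,\nn_-)=-2$. The \emph{right} and \emph{left rays} from $p$ are $s\mapsto\exp_p(b|s|\nn_\pm)$, $\pm s\geq0$. On their union we write
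\[
\phi=\phi_\mu(s)+f(s),\qquad r=b\,r_\mu(s)(1+k(s)),\qquad a=\nn_+r(p).
\]
The pair $U=(a,f)$ is free, and by \eqref{constr} it determines $k$ through
\begin{equation}\label{eq:k}
(r_\mu^2k')'=N^{-2}(1+k)(2f'+\Delta f'^2)\quad (s\ne0),\qquad k(0)=k'(0^-)=0,\quad k'(0^+)=a .
\end{equation}
The \emph{energy space} $\XX$ consists of the $U\in\RR\times H^1_{\rm loc}(\RR)$ such that
\[
\|U\|^2:=a^2+\int(1+s^2)f'^2<\infty,\qquad f(\pm\infty)=0,\qquad \int_0^1f=0 .
\]
The last condition only fixes the boost $\nn_\pm\mapsto\lambda^{\pm1}\nn_\pm$. Initial data are taken in the subspace $\XX_*$ defined by the norm
\[
\|U\|_*=\|U\|\quad\text{if }\mu\neq0,\qquad \|U\|_*=\|U\|+\|s(sf)'\|_{L^2}\quad\text{if }\mu=0 .
\]
The \emph{solution with data $U_0$} is the maximal development of $U_0$, with $b=1$, in the quadrant $u,v\geq0$. The coordinates are normalized by $p=(0,0)$, $\nn_+=\partial_v$, and $e^\sigma=N$ on the two rays.

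We say that the solution is \emph{$\delta$-close on $[0,T]$} if there is a continuous nondecreasing function $V$, with $V(0)=0$, having the following properties. The solution exists for $u\le T$ and for $v\le V(T)$. For each $u\le T$, we have $r_u=0$ at $p(u)=(u,V(u))$, and the rays from $p(u)$ are complete and carry data $U(u)\in\XX$ with $\|U(u)\|\le\delta$. We call the curve $\Gamma=\{p(u)\}$ the \emph{throat} and $b(u)=r(p(u))$ its radius. No assumption is made on $b$. The Bondi masses $M_\pm(u)$ are the limits of $m$ along the two rays. The Bondi time of the right end is $\tau(u)=-2\int_0^ur_u(u',\infty)\,du'$.

The first result describes all solutions that remain close.

\begin{theorem}\label{th:1}
Let $\mu\in(-1,1)$. There are $\delta,C>0$ such that the following is true whenever $\|U_0\|_*\le\delta$ and the solution is $\delta$-close on $[0,\infty)$. The function $\sigma$ is bounded on the quadrant, $V(u)$ and $\tau(u)$ tend to infinity, and
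\[
\sup_{u\geq0}\|U(u)\|\le C\|U_0\|,\qquad \lim_{u\to\infty}\|U(u)\|=0 .
\]
The limit $M=\lim M_+(u)$ exists and $|M-M_+(0)|\le C\|U_0\|^2$. Moreover,
\begin{enumerate}
\item if $\mu\neq0$, then $b(u)\to N_+M/\mu$;
\item if $\mu=0$ and $M=0$, then $b(u)$ has a limit in $(0,\infty)$;
\item if $\mu=0$ and $M\neq0$, then $b(u)^3/\tau(u)\to\frac{3\pi}4M^2$.
\end{enumerate}
\end{theorem}

In particular, such a wormhole stays traversable forever: from every point, light rays reach infinity in both ends. The second result shows that these solutions have codimension exactly one, and that they separate expanding throats from contracting ones.

\begin{theorem}\label{th:2}
Let $\mu\in(-1,1)$ and let $\delta$ be given by Theorem~\ref{th:1}. There are $c,\epsilon_0>0$, a splitting $\XX_*=\mathcal Y\oplus\RR\ee$ with $\mathcal Y$ closed, and a Lipschitz function
\[
h\colon\{Y\in\mathcal Y:\|Y\|_*<\epsilon_0\}\to\RR,\qquad h(0)=0,
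\]
such that the following holds for $U_0=Y+\theta\ee$ with $\|Y\|_*<\epsilon_0$ and $|\theta-h(Y)|<\epsilon_0$.
\begin{enumerate}
\item If $\theta=h(Y)$, the solution satisfies the assumptions of Theorem~\ref{th:1}.
\item If $\pm(\theta-h(Y))>0$, the solution is $\delta$-close only on a bounded interval, and $\pm a(u)\geq c$ at some time of this interval.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\mu=0$, formula \eqref{masses} below gives $M=f(0)-a/2+O(\|U_0\|^2)$, where $U_0=(a,f)$. We choose $\ee$ in the kernel of the linear form $f(0)-a/2$. Thus case (iii) occurs on the graph of $h$ for all $Y$ outside a quadratically thin neighborhood of a hyperplane of $\mathcal Y$. In this sense the massive wormholes are asymptotically stable in codimension one, and the Ellis wormhole is not.
\end{remark}

\subsection{Earlier work and comments on the proof}
We begin with the two studies closest to ours.

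Shinkai and Hayward \cite{SH} evolved perturbations of the Ellis wormhole numerically, from data on two light cones as above. They found that the throat either collapses to a black hole or inflates, and that a tuned pulse of radiation postpones this outcome for a limited time. Theorems~\ref{th:1} and~\ref{th:2} show that tuning a single parameter keeps the wormhole open for all time.

Gonz\'alez, Guzm\'an and Sarbach \cite{GGS1} carried out the linear analysis of the whole family and found a single unstable spherical mode; see also \cite{CPP,CPS}. In \cite{GGS2} they observed numerically both collapse and expansion, and transitions between the two within a family of data. More recent simulations are in \cite{Ka,Sh,XCY}. These works are linear or numerical, and they leave open what happens at the transition. We know of no earlier construction of the threshold solutions, and the law in Theorem~\ref{th:1}~(iii) does not seem to have been predicted.

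Wave maps on a \emph{fixed} Ellis background were studied in \cite{BK,Ro}. Hypersurfaces of asymptotically stable solutions are known for other geometric equations, for instance near the catenoid \cite{DKSW} and near extremal Reissner--Nordstr\"om black holes \cite{AKU}. Our results are restricted to spherical symmetry and give no rate for the decay of $U$. We also do not follow the solutions of Theorem~\ref{th:2}~(ii) after they leave the neighborhood of the wormhole.

The proof has three ingredients. First, a linear combination $E$ of the two Bondi masses is nonincreasing and is critical at the wormhole, where its Hessian has one negative direction. The monotonicity of the mass is used as in \cite{Ch,Da}, with the sign reversed. The critical point property of stationary solutions is classical \cite{SW}.

Second, far from the throat we compare $d\phi$ with the gradient of the static solution that has the same values of $(r,m,\phi)$. This is a nonlinear Darboux transformation, whose linearization is of the type used in \cite{GGS1}. The squares of the new variables are the fluxes of a mass defined by static extension, in the spirit of Bartnik \cite{Ba}. Estimating a transformed unknown from which the nondecaying directions have been removed, and recovering the solution by coercivity, is the technique of Kowalczyk, Martel and Mu\~noz \cite{KMM} for Klein--Gordon solitons in the energy space. They also obtain a Lipschitz graph by shooting followed by a difference estimate. Our flux estimate is related to the channels of energy of \cite{DKM}, and it yields a one-pass property in the sense of \cite{NS}.

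Third, for $\mu=0$ the masses do not control the scale $b$. We determine it from an exact identity for $r\cos\phi$.

\subsection{The degeneracy of the massless wormhole}
The limits of $\phi$ at the two ends are conserved, and we only consider data with the same limits as $\phi_\mu$. For $\mu\neq0$ this is no restriction, since by \eqref{jump} a small change of the limits amounts to a change of $\mu$ and a shift of $\phi$. At $\mu=0$ it is a restriction, because \eqref{jump} has a minimum there.

This minimum explains case (iii), by the following formal argument, which is not used in the proofs. Suppose that near the throat the solution is a wormhole of mass $M$ and large radius $b(\tau)$. Its parameter is about $M/b$, so the jump of $\phi$ across it exceeds $\pi$ by about $\frac\pi2M^2/b^2$. Further out, the field is an outgoing wave,
\[
\pm\phi\approx\frac\pi2-\frac{b(\tau-r)}r\approx\frac\pi2+\dot b-\frac br .
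\]
Matching the two descriptions gives $\dot b=\frac\pi4M^2/b^2$.

\section{Preliminaries}
Implicit constants depend only on $\mu$, and a subscript indicates any further dependence. Two large constants $R$ and $\ell_0$ are fixed in Sections~\ref{S:flux} and~\ref{S:scale}, and $\delta$ is chosen afterwards. We set $\epsilon=\|U_0\|$.

\subsection{Basic identities and Cauchy stability}
We have $r_{uv}=-2me^{2\sigma}/r^2$. Where $r_ur_v\neq0$, set $D=r_v^{-1}\partial_v$ and $\uD=r_u^{-1}\partial_u$. Then \eqref{wave}--\eqref{constr} give
\begin{equation}\label{ident}
Dm=-\frac F2(rD\phi)^2,\quad D\log\Big|\frac{r_u}F\Big|=-r(D\phi)^2,\quad r\uD(rD\phi)=-r\uD\phi-\frac{2m}{rF}\,rD\phi ,
\end{equation}
and the same identities with $u$ and $v$ exchanged.

Our solutions have $r\in C^1$, and $\phi,\sigma$ are continuous with first and mixed derivatives in $L^2_{\rm loc}$. Computations along null lines are justified by approximating the data by smooth ones, using the next lemma.

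\begin{lemma}\label{le:cauchy}
Fix a solution on a compact coordinate rectangle. Let $\Sigma$ be either the union of its two past sides or its timelike diagonal. Perturb the data on $\Sigma$ by at most $\varepsilon$, uniformly for $r,dr,\phi,\sigma$, in $L^2$ for $d\phi$ and, in the second case, in $L^1$ for $d\sigma$. If $\varepsilon$ is small, \eqref{wave} has a unique solution on the rectangle with the new data, and $r,dr,\phi,\sigma$ change by $O(\varepsilon)$ uniformly. The change in $r\phi_v$ is constant up to $O(\varepsilon)$ along each line $v=\mathrm{const}$, and likewise for $r\phi_u$. The constants depend on the fixed solution and on the rectangle.
\end{lemma}

\begin{proof}
Replace the last equation of \eqref{wave} by
\[
\Big(\sigma-\frac{\phi^2}2\Big)_{uv}=\frac{\phi\,(r_u\phi_v+r_v\phi_u)-r_{uv}}r,\qquad\text{where}\quad r_{uv}=-\frac{e^{2\sigma}+r_ur_v}r.
\]
The right-hand sides of the first two equations are smooth functions of $(r,dr,\phi,\sigma)$. The third is affine in $d\phi$, with coefficients of the same kind. The result follows by integration from $\Sigma$ along null lines, Picard iteration and Gronwall's inequality.
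\end{proof}

\subsection{Second variation of the masses}
Define
\[
E=-2(N_+M_++N_-M_-),\qquad f_1=\frac s\Delta,\qquad f_1^\pm=f_1\mathbf 1_{\pm s>0},\qquad \omega(f)=\frac{\int_{-1}^0f}{\int_{-1}^0f_1}.
\]
We write $\|f\|$ for $\|(0,f)\|$. Note that $|f(s)|\lesssim\langle s\rangle^{-1/2}\|f\|$ and, by Hardy's inequality, $\|f\|_{L^2}\lesssim\|f\|$.

\begin{proposition}\label{pr:coer}
For small $U\in\XX$,
\begin{equation}\label{expand}
\frac{M_\pm}b=\pm\frac\mu{N_\pm}+O(\|U\|),\qquad \frac Eb=q(U)+O(\|U\|^3),\qquad q(U)=q_0(f)-a\Lambda(f),
\end{equation}
where $\Lambda$ is a bounded linear form and $q_0$ is a bounded quadratic form with
\begin{equation}\label{q0}
q_0(f)\gtrsim\|f-\omega(f)f_1^-\|^2 .
\end{equation}
There is $c_0>0$ such that $q$ is coercive on the kernel of $\beta(U):=a+c_0\,\omega(f)$. In particular,
\begin{equation}\label{coer}
\|U\|^2\lesssim E/b+C\beta^2 .
\end{equation}
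Finally, there is $\ee=(a,f)\in\XX$, with $f$ compactly supported and $f(0)=a/2$, such that $\beta(\ee)=1$ and $q(\ee)<0$.
\end{proposition}

\begin{proof}
\emph{Expansion.} Let $\hat r=r/b$. Integrating the first equation of \eqref{wave} along the rays, we find
\[
2m/b=\hat r-s\hat r'\quad(s>0),\qquad 2m/b=\hat r-(s+a)\hat r'\quad(s<0).
\]
The function $j=N^2r_\mu$ satisfies $j''=j/\Delta^2$, $j(0)=1$, $j'(0)=2\mu$ and $j-sj'=j/\Delta$. Hence $j=N_\pm|s|+O(|s|^{-1})$ and $j'=\pm N_\pm+O(s^{-2})$ at $\pm\infty$. Since $\hat r''=\hat r\phi'^2$, we have $(\hat rj'-\hat r'j)'=-(1+k)(2f'+\Delta f'^2)$. Integration gives
\begin{equation}\label{masses}
\begin{aligned}
2N_+M_+/b&=2\mu-a-\int_0^\infty(1+k)(2f'+\Delta f'^2),\\
2N_-M_-/b&=-2\mu+a(1+k(-\infty))-\int_{-\infty}^0(1+k)(2f'+\Delta f'^2).
\end{aligned}
\end{equation}
By \eqref{eq:k}, $|k|+\Delta|k'|\lesssim\|U\|$ and, uniformly in $s$,
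\[
k=k_f+a\int_0^{\max(s,0)}r_\mu^{-2}+O(\|U\|^2),\qquad\text{where}\quad k_f(0)=0,\quad r_\mu^2k_f'=2\int_0^s\frac{f'}{N^2}.
\]
As $\int_\RR f'=0$, this proves \eqref{expand} with
\[
q_0(f)=\int_\RR(\Delta f'^2+2k_ff'),\qquad\Lambda(f)=k_f(-\infty)+2\int_0^\infty\frac f{r_\mu^2}.
\]

\emph{The form on a half-line.} Let $q^+$ be the part of $q_0$ coming from $s>0$. We consider it on all functions of finite norm that vanish at $+\infty$. We claim that $q^+\geq0$, with kernel $\RR f_1$. Integrating by parts, the associated bilinear form is
\[
q^+(f,\tilde f)=\int_0^\infty\tilde f'\,\mathcal Tf,\qquad \mathcal Tf=\Delta f'+k_f-\frac{2J_f}{N^2},\qquad J_f=\int_s^\infty\frac f{r_\mu^2}.
\]
For $f=f_1$ we have $k_f=s^2/\Delta$ and $J_f=1/(2r_\mu^2)$, so $\mathcal Tf_1=0$. Next, let $f_2=\int_s^\infty2s\Delta^{-2}>0$, for which $k_{f_2}'=-2s^2\Delta^{-2}$. Using $\int_s^\infty2s(1+\mu s)\Delta^{-2}=1-s^2/\Delta$, one checks that $N^2(\mathcal Tf_2-k_{f_2}(\infty))$ has zero derivative and vanishes at infinity. Thus $\mathcal Tf_2$ is the constant $-2J_{f_2}(0)$, and
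\begin{equation}\label{f2}
q^+(f_2,f)=2J_{f_2}(0)f(0),\qquad J_{f_2}(0)>0 .
\end{equation}
If $f$ is in the kernel, then $\mathcal Tf=0$, and $f(0)=0$ by \eqref{f2}. So $(f,k_f,k_f',J_f)$ solves a first order linear system, and its first three components vanish at $0$. The kernel is therefore $\RR f_1$ for every $\mu$.

The form $q^+=\int(\Delta f'^2-2k_f'f)$ is a compact perturbation of a coercive form, and it depends continuously on $\mu$. Its nullity is constant, hence so is its Morse index. Take $\mu=0$ and $\vartheta=\arctan s$. If $f(0)=0$, then $q^+(f)=\int_0^{\pi/2}(f_\vartheta^2-4f^2)\,d\vartheta\geq0$ by Wirtinger's inequality. By \eqref{f2}, $f_2$ is $q^+$-orthogonal to these functions and $q^+(f_2)>0$. The index is thus zero, and the claim is proved.

\emph{Conclusion.} The reflection $(s,\mu)\mapsto(-s,-\mu)$ treats $s<0$. So $q_0$ is coercive modulo the span of $f_1^+$ and $f_1^-$, and the condition $\int_0^1f=0$ gives \eqref{q0}. Write $f=\omega f_1^-+\tilde f$, with $\omega=\omega(f)$, and note that $\Lambda(f_1^-)=1$. If $\beta=0$, then
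\[
q=q_0(\tilde f)+c_0\omega^2+c_0\omega\Lambda(\tilde f),
\]
which is coercive for small $c_0$. Finally, fix $\tilde f$ with $\tilde f(0)=\frac12$ and $\int_0^1\tilde f=0$. For large $K$, the vector $(1,\tilde f+Kf_1^-)$ has $q<0<\beta$. Truncating at infinity and normalizing, we obtain $\ee$.
\end{proof}

\subsection{Evolution over bounded times}

\begin{lemma}\label{le:step}
Let $\ell\geq1$. If $\epsilon$ is small depending on $\ell$, the solution is $C_\ell\epsilon$-close on $[0,\ell]$. On this interval, $|b-1|+|V(u)-u|\le C_\ell\epsilon$, and $M_+$ and $M_-$ are nondecreasing.
\end{lemma}

\begin{proof}
Let $\ell'\gg\ell$. By Lemma~\ref{le:cauchy}, the solution is $C_{\ell'}\epsilon$-close to the static one on $[0,\ell']^2$. Since $(rr_u)_v=-e^{2\sigma}$, the function $r_u(u,\cdot)$ has a unique zero $V(u)$, which is simple. By \eqref{constr}, $V$ is nondecreasing. The mean of $\phi$ over $0\le s\le\lambda$ has a positive derivative in $\lambda$ near $1$, so the condition $\int_0^1f=0$ selects a unique boost. It follows that $b(u)$ and $\beta(u):=\beta(U(u))$ depend continuously on $u$ and on the functions $(r,dr,\phi,\sigma)$ near $p(u)$, in the uniform norm. Moreover,
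\begin{equation}\label{localbeta}
|b(u)-1|+|V(u)-u|+|\beta(u)|\lesssim\sup\big|(r,dr,\phi,e^\sigma)-(r_\mu,dr_\mu,\phi_\mu,N)\big|,
\end{equation}
where the supremum is over a neighborhood of $(u,u)$ of fixed size.

Now consider the strip $0\le u\le2\ell$, $v\geq\ell'$. By \eqref{wave} and \eqref{constr}, the signs $r_u<0<r_v$ persist as long as the solution exists. Then $m_v\le0\le m_u$ by \eqref{ident}, and so
\[
M_+(0)\le m\le m(2\ell,\ell').
\]
The oscillation of $m$ in the strip is thus at most $\varepsilon:=C/\ell'+C_{\ell'}\epsilon$. Hence $F\sim1$, and the integrals of $(rD\phi)^2|dr|$ and $(r\uD\phi)^2|dr|$ along the corresponding null segments are $O(\varepsilon)$. The second identity in \eqref{ident} gives $r_v\sim-r_u\sim1$, so $\sigma$ is bounded. With these bounds, local existence continues the solution to the whole strip.

The same bounds give $|\phi(u,v)-\phi(0,v)|\le C_\ell/r$, so $\phi\to\phi_+$ on each right ray. They also show that the part $v\geq\ell'$ of this ray contributes $O(\varepsilon)$ to $\|U(u)\|^2$. Since $m_u\geq0$, $M_+$ is nondecreasing. The left end is treated in the same way. Choosing $\ell'$ large and then $\epsilon$ small, we may apply \eqref{coer} to $U(u)$. Together with $E(u)\le E(0)\lesssim\epsilon^2$ and \eqref{localbeta}, it gives $\|U(u)\|\le C_\ell\epsilon$.
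\end{proof}

After scaling, Lemma~\ref{le:step} can be restarted from any point $p(u)$. In particular, $M_\pm$ are nondecreasing and $E$ is nonincreasing as long as the solution is $\delta$-close.

\subsection{Exterior regions and comparison of coordinates}
Let $\bar b(u)=\max_{[0,u]}b$. We call $T$ \emph{admissible} if the solution is $\delta$-close on $[0,T]$ and $b\geq\bar b/2$ on this interval. The second condition will turn out to be automatic (Lemma~\ref{le:adm}). Until then we assume that $T$ is admissible. The right exterior region is
\[
\DD=\{(u,v):0\le u\le T,\ v>V(u),\ r\geq R\,\bar b(u)\}.
\]
The left one is defined in the same way from the left rays. Statements about $\DD$ carry over to it under the reflection $(u,v,\phi,\mu)\mapsto(v,u,-\phi,-\mu)$.

Set $\psi=\phi_+-\phi$. The bound on $U(u)$ shows that in $\DD$,
\begin{equation}\label{ext}
r_u<0<r_v,\qquad |m|+r\psi^2\lesssim\bar b(u).
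\end{equation}
By \eqref{constr}, if $(u,v)\in\DD$, then $\DD$ contains the segment $[0,u]\times\{v\}$ and the half-line $\{u\}\times[v,\infty)$.

The coordinates $(\tilde u,\tilde v)$ \emph{adapted to $p(u)$} are $b(u)$ times the normalized coordinates of the solution with data $U(u)$. They are defined in the future of $p(u)$.

\begin{lemma}\label{le:coord}
As $\delta\to0$, the derivatives $d\tilde u/du$ and $d\tilde v/dv$ tend to $1$, uniformly on the future of $p(u)$ and uniformly in $u\le T$. If every $T$ is admissible and $U(u)\to0$, they converge uniformly to positive constants as $u\to\infty$.
\end{lemma}

\begin{proof}
Let $\ell\geq R$, and take a point of the right ray from $p(u)$ where $r\geq\ell\bar b(u)$. By \eqref{ident} and \eqref{ext}, $\int(r\uD\phi)^2|dr|\lesssim\bar b(u)$ on $[0,u]\times\{v\}$. Hence $r_v=(1+O(1/\ell))\,r_v(0,v)$. On the other hand,
\[
r_{\tilde v}=N^2(r_\mu(1+k))'=N_+(1+k(+\infty))+O(1/\ell).
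\]
The same formula gives $r_v(0,v)$ in terms of the function $k_0$ of the initial data. Therefore
\[
d\tilde v/dv=1+k_0(+\infty)+O(1/\ell+\|U(u)\|).
\]
To reach the rest of the ray, apply this formula at an earlier point of $\Gamma$, at adapted distance $C\ell b$ from $p(u)$, with $C$ so large that it covers all $v\geq V(u)$. If there is no such point, use the origin, whose adapted coordinates are $(u,v)$. By Lemma~\ref{le:cauchy}, on the remaining part of the ray, the derivative of one adapted coordinate with respect to the other is $1+O(C_\ell\|U\|)$, with $U$ taken at the earlier point. Since $\ell$ is arbitrary, both statements follow for $\tilde v$. The proof for $\tilde u$ is the same.
\end{proof}

Every point of the development with $u\le T$ or $v\le V(T)$ lies on a ray from $\Gamma$. Thus $|\sigma|+|dr|\lesssim1$ at all such points, and
\begin{equation}\label{geom}
r\sim b(u)+v-V(u)\quad\text{for }v\geq V(u),\qquad r_v\sim-r_u\sim1\quad\text{in }\DD .
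\end{equation}
Lemmas~\ref{le:step} and~\ref{le:coord} also show that \emph{$b$ varies slowly}: when $u$ increases by $b(u)$, the radius changes by a factor $1+O(\|U(u)\|)$, and $V$ increases by nearly $b(u)$.

\section{Flux estimate for the transformed variables}\label{S:flux}
\subsection{Transformed variables}
For a static solution, put $z=1/r$ and $Q=r^2\,d\phi/dr$. Then \eqref{ident} becomes
\[
\frac{dm}{dz}=\frac F2Q^2,\qquad\frac{d\psi}{dz}=Q,\qquad\frac{dQ}{dz}=\frac{2mQ}F,\qquad F=1-2mz .
\]
This system is regular at $z=0$. Consider the solution equal to $(m_\infty,0,Q_\infty)$ there. By scaling, $(mz,\psi,Qz)$ is an analytic function of $(m_\infty z,Q_\infty z)$, equal to $(m_\infty z,Q_\infty z,Q_\infty z)$ to first order. Set $y=m/r$. By the inverse function theorem, there are analytic functions $G,\Pi$ near $(0,0)$ such that these solutions satisfy
\[
m_\infty=rG(y,\psi),\qquad r\frac{d\phi}{dr}=\Pi(y,\psi).
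\]
The function $G$ is even in $\psi$ and $\Pi$ is odd. Hence
\begin{equation}\label{GPi}
G=y+O(y^2+\psi^2),\qquad\Pi_\psi=1+O(|y|+\psi^2),\qquad |\Pi|+|\Pi_y|\lesssim|\psi| .
\end{equation}
For a general solution and $R$ large, \eqref{ext} allows us to define in $\DD$
\[
\MM=rG(y,\psi),\qquad w=rD\phi-\Pi(y,\psi),\qquad\uw=r\uD\phi-\Pi(y,\psi).
\]
Thus $\MM$ is the mass of the static solution that passes through $(r,m,\phi)$ and has limit $\phi_+$.

\begin{lemma}\label{le:darboux}
The following identities hold in $\DD$, as do those obtained by exchanging $(D,w)$ with $(\uD,\uw)$:
\begin{align}
D\MM&=-\tfrac12FG_y\,w^2,\label{bogo}\\
r\uD w&=-\frac{2y}Fw-(1-\Pi_\psi-F\Pi\Pi_y)\uw+\tfrac12F\Pi_y\uw^2 .\label{dirac}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ident}, with $\zeta=rD\phi$,
\[
D\MM=G-yG_y-G_\psi\zeta-\tfrac12FG_y\zeta^2 .
\]
This polynomial vanishes at $\zeta=\Pi$, because $\MM$ is constant on static solutions. We show that the root is double. Denote by a dot a variation of the static solution at fixed $r$, and let $Z=\dot m+r^2F\phi_r\dot\phi$. The static equations give $(r^2F\phi_r)_r=r\phi_r^2\cdot r^2F\phi_r$, and then $Z_r=r\phi_r^2Z$. Since $Z\to\dot m_\infty$ at infinity, $\dot m_\infty$ vanishes exactly when $Z=r(\dot y-F\Pi\dot\psi)$ does. So $G_\psi=-F\Pi G_y$, which proves \eqref{bogo}.

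Next, \eqref{ident} gives
\[
r\uD w=-(\Pi+\uw)-\frac{2y}F(\Pi+w)+\Pi_y\Big(y+\frac F2(\Pi+\uw)^2\Big)+\Pi_\psi(\Pi+\uw).
\]
The terms without $w$ or $\uw$ form a function of $(y,\psi)$. It vanishes on static solutions, and hence identically. The remaining terms are those of \eqref{dirac}.
\end{proof}

\subsection{The flux estimate}
In the left exterior region we define the reflected quantities, and we still denote by $w$ the one containing $\phi_v$ and by $\uw$ the one containing $\phi_u$. Set
\[
A(v)=\sup_u|w(u,v)|,\qquad B(u)=\sup_v|\uw(u,v)|,\qquad\Phi(T)=\int A^2dv+\int B^2du,
\]
where the suprema are over both exterior regions and $\sup\emptyset=0$.

\begin{proposition}\label{pr:flux}
If $R$ is large and $\delta$ is small, then for every admissible $T$,
\begin{equation}\label{flux}
\Phi(T)\lesssim\epsilon^2+E(0)-E(T).
\end{equation}
\end{proposition}

\begin{remark}
No spectral information enters \eqref{flux}. The transformation removes the coupling of size $1/r$ between $r\phi_u$ and $r\phi_v$ in \eqref{ident}, and leaves an integrable one.
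\end{remark}

\begin{proof}
It is enough to treat $\DD$. By \eqref{ext}, \eqref{geom}, \eqref{GPi} and \eqref{dirac},
\[
|\partial_uw|\lesssim\frac{\bar b}{r^2}(|w|+|\uw|)+\frac{\bar b^{1/2}}{r^{3/2}}\uw^2 .
\]
Since $|\MM|\lesssim\bar b$, identity \eqref{bogo} gives $\int_0^u\uw^2du'\lesssim\bar b(u)$. Hence, along $[0,u]\times\{v\}$,
\[
\int_0^u\Big(\frac{\bar b}{r^2}+\frac{\uw^2}r\Big)du'\lesssim\frac{\bar b(u)}{r(u,v)}\le\frac1R .
\]
The Cauchy--Schwarz inequality yields
\begin{equation}\label{pointw}
|w(u,v)-w(0,v)|^2\lesssim\frac{\bar b(u)}{r(u,v)}\int_0^u\frac{\bar b}{r^2}(w^2+\uw^2)\,du' .
\end{equation}
In the same way, for $v\le v_1$,
\[
|\uw(u,v)-\uw(u,v_1)|^2\lesssim\frac1R\int_v^{v_1}\frac{\bar b}{r^2}(w^2+\uw^2)\,dv' .
\]
Let $\Phi_1$ be defined like $\Phi$, using only $\DD\cap\{v\le v_1\}$, with $v_1$ large. It is finite by the local theory. The integral of $\bar b/r^2$ along any null line in $\DD$ is $O(1/R)$. Taking suprema and integrating, we get
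\[
\Phi_1\lesssim\int w(0,v)^2dv+\int_0^T\uw(u,v_1)^2du+R^{-2}\Phi_1 .
\]
We fix $R$ so that the last term is absorbed.

On the initial ray, $w$ vanishes when $U_0=0$, and $|w|\lesssim|sf'|+|f|+\epsilon/s$. So the first integral is $O(\epsilon^2)$. By \eqref{bogo}, the second is $O(\MM(T,v_1)-\MM(0,v_1))$. Along a ray of finite energy $r\psi^2\to0$, and so $\MM\to M_+$. As $v_1\to\infty$, this bound becomes $O(M_+(T)-M_+(0))$. It is $O(E(0)-E(T))$ because both masses are nondecreasing.
\end{proof}

\section{Estimates near the throat}
Let $\ell\geq8R$ and $L=K\ell$, where $K$ is a large constant. We call $u$ \emph{interior} if the interval $[u-2Lb(u),u+2Lb(u)]$ is contained in $[0,T]$. For such $u$, define the local flux $\alpha\geq0$ by
\[
\alpha(u)^2=\frac1{b(u)}\Big(\int_{|v-V(u)|\le Lb(u)}A^2dv+\int_{|u'-u|\le Lb(u)}B^2du'\Big).
\]
Let $I(u)$ be the sum of $\int w^2dv$ over the exterior part of the right ray from $p(u)$ and of $\int\uw^2du'$ over the exterior part of the left ray. By the definitions, Fubini's theorem and the slow variation of $b$,
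\begin{equation}\label{alphaI}
I(u)\le\int_{V(u)}^\infty A^2+\int_u^\infty B^2,\qquad\int_\Gamma\alpha^2dt\le C_\ell\Phi(T),
\end{equation}
the last integral being over interior points.

Let $S^+$ be the static solution with limit $\phi_+$ that passes through the values of $(r,m,\phi)$ at the point $r=\ell b(u)$ of the right ray from $p(u)$. Define $S^-$ likewise on the left. When $U(u)$ is small, $S^\pm$ is a wormhole with a parameter $\mu^\pm$ close to $\mu$, a radius $b^\pm$ close to $b$, and a shifted scalar field. Indeed, the wormhole with parameter $\mu'$ and radius $b'$ has $(m_\infty,Q_\infty)=b'(\mu',1)/N_+(\mu')$, and this map is a local diffeomorphism.

\begin{proposition}\label{pr:throat}
Let $u$ be interior, and suppose that the supremum $\delta'$ of $\|U\|$ over $[u-2Lb,u+2Lb]$ is small depending on $\ell$.
\begin{enumerate}
\item Scale so that $b(u)=1$. For each sign there are null coordinates, whose differentials at $p(u)$ are $1+O(C_\ell\delta')$ times the adapted ones, with the following property. On a rectangle containing the parts $r\le\ell$ of the null lines through $p(u)$, the functions $r,dr,\phi,\sigma$ differ from those of $S^\pm$ by at most $C_\ell\alpha$. The derivatives $\phi_v$ and $\phi_u$ differ by at most $C_\ell(\alpha+A)$ and $C_\ell(\alpha+B)$.
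\item At time $u$,
\begin{gather}
|a|+|b^\pm/b-1|+|\mu^+-\mu^-|+|(\mu^+)^2-\mu^2|\le C_\ell\alpha,\label{match}\\
M_\pm=\pm\frac{b^\pm\mu^\pm}{N_\pm(\mu^\pm)}+O(I),\label{massmatch}\\
\|U\|^2\lesssim E/b+C_\ell\alpha^2 .\label{coer2}
\end{gather}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Proof of (i).} We solve the equations sideways from the curve $r=\ell$. By Lemma~\ref{le:cauchy}, applied from $p(u-2L)$, the solution is $C_\ell\delta'$-close to the static one, in adapted coordinates, on the square of half-side $L$ centered at $p(u)$. In this square the right component of $\{r=\ell\}$ is a timelike arc contained in $\DD$. The $L^2$ norms of $w$ and $\uw$ on the arc are at most $\varepsilon:=C_\ell\min(\alpha,\delta')$.

Choose null coordinates in which this arc is a line $x=\mathrm{const}$ and $\sigma$ is constant on it, both constants being those of $S^+$ at $r=\ell$. On the arc,
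\begin{gather*}
r_v=-r_u=e^\sigma\sqrt F,\qquad r\phi_v=r_v(\Pi+w),\qquad r\phi_u=r_u(\Pi+\uw),\\
2r_v(\sigma_v-\sigma_u)=-r(\phi_u^2+\phi_v^2)-2r_{uv}.
\end{gather*}
The last identity follows from $(\partial_u+\partial_v)^2r=0$ and \eqref{constr}. The first shows that the new coordinates are $C^1$-close to the adapted ones, up to a translation. By these formulas and \eqref{ident}, the derivatives of $\phi$ and $m$ along the arc are $O(|w|+|\uw|+w^2+\uw^2)$. So $\phi$ and $m$ stay within $C_\ell\varepsilon$ of their values for $S^+$. All the Cauchy data are then within $C_\ell\varepsilon$ of those of $S^+$, in the sense of Lemma~\ref{le:cauchy}. For large $K$, the rectangle having the arc as its diagonal contains the required segments, and that lemma gives (i). The left side is identical.

\emph{Proof of (ii).} Since $r_u=0$ at $p(u)$, this point is within $C_\ell\alpha$ of the throat of $S^\pm$. This gives the bounds on $a$ and $b^\pm$. It also gives boosts $\lambda^\pm$ close to $1$ such that, for $|s|\le1$,
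\begin{equation}\label{repr}
\phi_\mu(s)+f(s)=\phi_\pm(\mu)-\phi_\pm(\mu^\pm)+\phi_{\mu^\pm}\big((\lambda^\pm)^{\operatorname{sgn}s}s\big)+O(C_\ell\alpha).
\end{equation}
The functions $1$, $s\phi_\mu'$ and $\partial_\mu\phi_\mu$ vanish at $0$ to orders $0$, $1$ and $2$, so they are linearly independent on $[0,1]$. Comparing the two signs in \eqref{repr}, we obtain $|\mu^+-\mu^-|\le C_\ell\alpha$ and
\[
(\phi_+-\phi_-)(\mu^+)=(\phi_+-\phi_-)(\mu)+O(C_\ell\alpha).
\]
With \eqref{jump}, this completes \eqref{match}. Estimate \eqref{massmatch} follows by integrating \eqref{bogo} from $r=\ell b$ to infinity.

As $\partial_\mu\phi_+=-f_2(0)\neq0$, formula \eqref{repr} at $s=0$ gives $|\mu^+-\mu|\lesssim|f(0)|+C_\ell\alpha$. The condition $\int_0^1f=0$ gives the same bound for $|\lambda^+-1|$, and hence for $|\omega(f)|$. Also $f(0)^2\lesssim q_0(f)$ by \eqref{q0}, since $f_1^-(0)=0$. Therefore
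\[
\|U\|^2\lesssim q_0(f)+C_\ell\alpha^2=E/b+a\Lambda(f)+O(\|U\|^3)+C_\ell\alpha^2,
\]
and \eqref{coer2} follows from $|a|\le C_\ell\alpha$.
\end{proof}

\section{Evolution of the radius}\label{S:scale}
\subsection{An identity in the massless case}
Let $\mu=0$, so that $\phi_\pm=\pm\pi/2$ and $\sigma=0$ on the initial rays. By \eqref{wave}, the function $X=r\cos\phi$ satisfies
\begin{equation}\label{eq:X}
X_{uv}=-\sigma_{uv}X .
\end{equation}
On the initial rays, $X=(1+k)(\cos f-s\sin f)$. Since $\langle s\rangle|f|+\langle s\rangle^2|k'|\lesssim\|U_0\|_*$, differentiation gives
\begin{equation}\label{Xdata}
\|X'\|_{L^1}\lesssim\|\langle s\rangle X'\|_{L^2}\lesssim\|U_0\|_* .
\end{equation}
Near $\Gamma$ we set $\Xi=\log X+\sigma$. On $\Gamma$ we have $X=b\cos f(0)$ and $e^{2\sigma}=\frac{d\tilde u}{du}\frac{d\tilde v}{dv}$. Here and below, $d\tilde u$ and $d\tilde v$ refer at each point of $\Gamma$ to the coordinates adapted to that point. By Lemma~\ref{le:coord}, $\Xi-\log b$ is uniformly small, and it converges if $U\to0$.

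\begin{proposition}\label{pr:scale}
Let $\mu=0$ and $\|U_0\|_*\le\delta$. On any arc $\Gamma'$ of $\Gamma$ where Proposition~\ref{pr:throat} applies,
\begin{equation}\label{scale}
d\Xi=\Big(\frac\pi4+O(\ell^{-1/2})\Big)\frac{(\mu^+)^2}b\,(d\tilde u+d\tilde v)+\mathcal R\,dt,\qquad\int_{\Gamma'}|\mathcal R|\,dt\le C_\ell\frac{\|U_0\|_*+\Phi(T)}{b(u_1)},
\end{equation}
where $p(u_1)$ is the initial point of $\Gamma'$.
\end{proposition}

\begin{proof}
By reflection and \eqref{match}, it suffices to treat $\Xi_v\,dv$. At $p=(u,v)\in\Gamma'$, equation \eqref{eq:X} gives
\begin{equation}\label{Xiv}
\Xi_v(p)=\frac{X_v(0,v)}{X(p)}+\int_0^u\sigma_{uv}\Big(1-\frac X{X(p)}\Big)(u',v)\,du' .
\end{equation}
By \eqref{Xdata}, the first term can be put in $\mathcal R$. For the integral, we scale so that $b(u)=1$ and split it at $r=\ell$.

\emph{The part $r\le\ell$.} We have $\phi_+(\mu^+)=\pi/2-\mu^++O((\mu^+)^2)$. Expanding the explicit formulas for $S^+$, we find on this range
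\[
X=1-\mu^+\arctan s+O(C_\ell(\mu^+)^2),\qquad\sigma_{uv}=\frac{2\mu^+s}{(1+s^2)^2}+O(C_\ell(\mu^+)^2).
\]
Moreover,
\[
\int_0^\infty\frac{2s\arctan s}{(1+s^2)^2}\,ds=\frac\pi4 .
\]
By Proposition~\ref{pr:throat}~(i) and \eqref{wave}, replacing the solution by $S^+$ changes $X$ by at most $C_\ell\alpha$. It changes $\sigma_{uv}$ by at most $C_\ell(\alpha+A(v))$ in $L^1(du')$. Taking the change of coordinates into account, this part of the integral equals
\[
\Big(\frac\pi4+O(\ell^{-2}+C_\ell\delta')\Big)(\mu^+)^2\frac{d\tilde v}{dv}+O\big(C_\ell(\alpha+A)(|\mu^+|+\alpha)\big).
\]
The last term is at most $\ell^{-1/2}(\mu^+)^2+C_\ell(\alpha^2+A^2)$. Using \eqref{match}, we also record that at $r=\ell$,
\begin{equation}\label{atell}
|\MM|+|X-X(p)|\lesssim|\mu^+|+C_\ell\alpha .
\end{equation}

\emph{The part $r\geq\ell$.} In $\DD$ we have $X=r\sin\psi$ and
\[
\uD X=\sin\psi-(\Pi+\uw)\cos\psi,\qquad\sigma_{uv}=\frac{e^{2\sigma}}{r^2}\big(2y-F(\Pi+w)(\Pi+\uw)\big).
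\]
The static solutions with $G=0$ are Ellis wormholes or flat space, for which $2y=\sin^2\psi$ and $\Pi=\tan\psi$. Hence $\sin\psi-\Pi\cos\psi=O(|\psi G|)$ and $2y-F\Pi^2=O(|G|)$. Since $|\psi|\lesssim r^{-1/2}$,
\begin{equation}\label{farX}
\begin{gathered}
|\uD X+\uw\cos\psi|=|DX+w\cos\psi|\lesssim r^{-3/2}|\MM|,\\
|\sigma_{uv}|\lesssim r^{-3}|\MM|+r^{-5/2}(|w|+|\uw|)+r^{-2}|w\uw| .
\end{gathered}
\end{equation}
For $\lambda=2\ell,4\ell,\dots$, set
\[
B_\lambda^2=\frac1\lambda\int_{\ell\le r\le\lambda}\uw^2du',\qquad\Theta_\lambda=|\mu^+|+C_\ell\alpha+A(v)+B_\lambda .
\]
By \eqref{bogo}, $\lambda B_\lambda^2\lesssim1$. On $\ell\le r\le\lambda$, estimates \eqref{bogo}, \eqref{atell} and \eqref{farX} give in turn
\[
|\MM|\lesssim\lambda^{1/2}\Theta_\lambda,\qquad|X-X(p)|\lesssim\lambda\Theta_\lambda,\qquad\int_{\lambda/2\le r\le\lambda}|\sigma_{uv}|\,du'\lesssim\lambda^{-3/2}\Theta_\lambda .
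\]
So this part of the integral is bounded by a multiple of
\[
\sum_\lambda\lambda^{-1/2}\Theta_\lambda^2\lesssim\ell^{-1/2}(\mu^+)^2+C_\ell\alpha^2+A^2+\int_{r\geq\ell}r^{-3/2}B^2du' .
\]

\emph{Integration of the errors.} In the original scale, the terms not proportional to $(\mu^+)^2$ are bounded by
\[
\frac{C_\ell}{b(u)}(\alpha^2+A^2)+\frac C{b(u)^{1/2}}\int_{r\geq\ell b(u)}r^{-3/2}B(u')^2du' .
\]
Integrate in $v$, and use $b(u)\geq b(u_1)/2$, \eqref{alphaI} and $r_v\sim1$. The result is at most $C_\ell\Phi(T)/b(u_1)$.
\end{proof}

We fix $\ell_0\geq8R$ so that the coefficient in \eqref{scale} is positive. From now on $\ell=\ell_0$, unless we say otherwise, and $\delta$ is small enough for Proposition~\ref{pr:throat} to apply at all interior times.

\subsection{Lower bound on the radius}

\begin{lemma}\label{le:adm}
If $\|U_0\|_*\le\delta$ and the solution is $\delta$-close on $[0,T]$, then $T$ is admissible.
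\end{lemma}

\begin{proof}
Let $\mu\neq0$. By \eqref{expand}, the masses $M_\pm$ have opposite signs. Both are nondecreasing, so one gives a lower bound on $b$ and the other an upper bound. Thus $b=1+O(\delta)$.

Let $\mu=0$. If the claim fails, we may assume that $T$ is the first time at which $b=\bar b/2$. Then $T$ is admissible. Choose $u_1<T$ with $b(u_1)=\bar b(T)$. By \eqref{flux} and \eqref{expand}, $\Phi(T)\lesssim\delta^2b(u_1)$. All points of $[u_1,T]$ are interior, except in two end intervals on which $\log b$ varies by $O(\delta)$. On the remaining interval, \eqref{scale} shows that $\Xi$ decreases by at most $C\delta$. Since $\Xi-\log b$ is small, this contradicts $b(T)=b(u_1)/2$.
\end{proof}

\section{Ejection and proof of Theorem~\ref{th:1}}
\subsection{The sign of the energy}

\begin{lemma}\label{le:sign}
Let $\|U_0\|_*\le\delta$, and let the solution be $\delta$-close on $[0,T]$.
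\begin{enumerate}
\item If $E(T)\geq0$, then $\|U\|\lesssim\epsilon$ on $[0,T]$.
\item Suppose that $E(u_0)<0$, and set $u_{n+1}=u_n+5Lb(u_n)$. Then $\beta$ does not vanish on $[u_0,T]$, and
\begin{equation}\label{growth}
-E(u_n)\geq c\,|E(u_0)|\,e^{2\nu n}\qquad\text{as long as }u_n\le T .
\end{equation}
Here $\nu>0$ depends only on $\mu$, and $c>0$ also on an upper bound for $\epsilon^2/|E(u_0)|$. The solution is not $\delta$-close on $[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), $\Phi(T)\lesssim\epsilon^2$. Since $b\geq1/2$, estimate \eqref{coer2} gives the claim at interior times. Lemma~\ref{le:step} covers the two end intervals.

In case (ii), the numbers $e_n=-E(u_n)$ are positive and nondecreasing, and $\beta\neq0$ by \eqref{coer}. The times $u_1,\dots,u_n$ are interior for $[0,u_{n+1}]$, and the intervals defining the $\alpha(u_j)$ are disjoint. By \eqref{coer2}, $e_j\lesssim b(u_j)\alpha(u_j)^2$. Thus \eqref{flux} gives
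\[
\Sigma_n:=e_1+\dots+e_n\le C(\epsilon^2+e_{n+1}).
\]
Since $\Sigma_n\geq ne_0$, we have $\Sigma_n\geq2C\epsilon^2$ for $n\geq2C\epsilon^2/e_0$. From then on $e_{n+1}\geq\Sigma_n/(2C)$, which proves \eqref{growth}. On the other hand, $e_n\lesssim\delta^2b(u_n)\le\delta^2(1+C\delta)^nb(u_0)$. For small $\delta$, the two bounds cannot hold for all $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:1}}
By Lemma~\ref{le:sign}, $E\geq0$ and $\|U\|\lesssim\epsilon$ at all times. Hence $\Phi(\infty)\lesssim\epsilon^2$, and each Bondi mass increases by $O(\epsilon^2)$ in total. The statements on $\sigma$ and $V$ follow from Lemma~\ref{le:coord} and its consequences. On the right ray from $p(u)$ we have $-rr_{\tilde u}=bs$, so
\begin{equation}\label{bondi}
d\tau=\frac{2N_+}{1+k(+\infty)}\,d\tilde u,
\end{equation}
and $\tau\to\infty$.

By slow variation, $u-2Lb(u)\to\infty$. Since $\Phi(\infty)<\infty$, both $\alpha$ and $I$ tend to zero. By \eqref{match}, $\mu^\pm\to\mu$ and $b^\pm/b\to1$. By \eqref{massmatch}, $M_\pm/b\to\pm\mu/N_\pm$, and so $E/b\to0$. Now \eqref{coer2} shows that $\|U\|\to0$. For $\mu\neq0$ we have also proved (i).

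\emph{Proof of (ii).} Here $M_+\le M=0$. Since $E\geq0$ and $M_-$ is nondecreasing, $M_-\le0$ as well. By \eqref{massmatch}, $\mu^+\le CI/b$ and $\mu^-\geq-CI/b$. Hence $|\mu^+|\lesssim\alpha+I/b$, and
\[
\int_\Gamma\frac{(\mu^+)^2}b\,dt\lesssim\int_\Gamma\alpha^2dt+\int_\Gamma\frac Ib\,dt .
\]
The first integral on the right is finite by \eqref{alphaI}. In the second, we estimate the contribution of the right rays by \eqref{pointw}. Fix $(u',v)\in\DD$, and consider the points $p(u)$ with $u\geq u'$ and $(u,v)\in\DD$. By \eqref{geom}, the integral of $dt/r(u,v)$ over these points is $O(\log(r/\bar b))$, with $r/\bar b$ evaluated at $(u',v)$. So the contribution is at most a multiple of
\[
\int v\,w(0,v)^2dv+\iint_\DD\frac{\bar b^{1/2}}{r^{3/2}}(A^2+B^2)\,du\,dv .
\]
The first term is finite by \eqref{Xdata} and \eqref{farX}. The second is $O(\Phi(\infty))$, because the weight has bounded integral along every null line in $\DD$. The left rays are treated in the same way. By \eqref{scale}, $\Xi$ has a finite limit, and therefore so does $\log b$.

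\emph{Proof of (iii).} Since $U\to0$, we have $b=o(u)$, and Propositions~\ref{pr:throat} and~\ref{pr:scale} apply for any fixed $\ell$ at late times. By \eqref{match} and \eqref{massmatch}, $b\mu^+\to M$. Let $\tau'=\int_\Gamma(d\tilde u+d\tilde v)$. By Lemmas~\ref{le:step} and~\ref{le:coord} and by \eqref{bondi}, $\tau'/\tau\to1$. Add to $\Xi$ a suitable constant and the tail of the convergent integral $\int\mathcal R\,dt$. We obtain a function $\tilde\Xi=\log b+o(1)$ such that
\[
\frac d{d\tau'}e^{3\tilde\Xi}=\Big(\frac{3\pi}4+O(\ell^{-1/2})+o(1)\Big)M^2 .
\]
All limit points of $b^3/\tau$ are therefore within $O(\ell^{-1/2})M^2$ of $\frac{3\pi}4M^2$. Letting $\ell\to\infty$ finishes the proof. \qed

\section{Proof of Theorem~\ref{th:2}}
Let $\mathcal Y=\XX_*\cap\ker\beta$, and let $\ee$ be given by Proposition~\ref{pr:coer}. We work in a ball $\|U_0\|_*<\epsilon_1\ll\delta$. We call $U_0$ a \emph{threshold datum} if its solution is $\delta$-close on $[0,\infty)$.

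\subsection{Existence of threshold data}
As long as the solution is $\delta$-close, \eqref{coer} and $b\geq1/2$ give $\|U\|\lesssim\epsilon+|\beta|$. Choose $\eta$ with $\epsilon_1\ll\eta\ll\delta$. By Lemmas~\ref{le:step} and~\ref{le:coord}, the solution stays $\delta$-close as long as $|\beta|\le2\eta$. Let $\mathcal O_\pm$ be the set of data for which there is a time $T$ with
\[
|\beta|<2\eta\ \text{ on }[0,T],\qquad\pm\beta(T)>\eta .
\]
These sets are open, by Lemma~\ref{le:cauchy} and the continuity of $\beta$ noted in the proof of Lemma~\ref{le:step}. By Lemma~\ref{le:sign}~(i), $E(T)<0$ at such a time. By part (ii) of that lemma, $\mathcal O_+$ and $\mathcal O_-$ are disjoint and contain no threshold datum. Any other datum has $|\beta|\le\eta$ at all times, and is a threshold datum.

Since $q(\ee)<0$, there is $C_0$ such that $E(0)<0$ whenever $U_0=Y+\theta\ee$ is small and $|\theta|>C_0\|Y\|$. By Lemma~\ref{le:sign}~(ii), such a datum lies in $\mathcal O_{\operatorname{sgn}\theta}$. By connectedness, for each small $Y$ there is $\theta=h(Y)$, with $|h(Y)|\le C_0\|Y\|$, which gives a threshold datum.

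Next we show that data in $\mathcal O_\pm$ reach $\pm a\geq c$. Let $T^*$ be the supremum of the times up to which the solution is $\delta$-close. It is finite, and it is large when $\epsilon_1$ is small. Choose $u$ with $T^*-u=10Lb(u)$, and let $u'=u+5Lb(u)$. Then $\|U(u)\|\gtrsim\delta$, since otherwise Lemma~\ref{le:step} would keep the solution $\delta$-close beyond $T^*$. By \eqref{coer2} and \eqref{flux},
\[
\delta^2b(u)\lesssim\epsilon^2+E(0)-E(u').
\]
Thus $q(U(u'))\le-c\delta^2$. As $q_0\geq0$, we get $a\Lambda(f)\geq c\delta^2$ at time $u'$, and so $|a|\gtrsim\delta$. Finally, $a$ has the sign of $\beta$. Otherwise we could increase $|a|$ until $\beta=0$. This decreases $q$, which contradicts the positivity of $q$ on $\ker\beta$.

\subsection{The difference of two threshold solutions}
The next proposition shows that $h$ is unique and Lipschitz. On each line $Y+\RR\ee$, the two intervals on either side of $h(Y)$ are then contained in $\mathcal O_+$ and $\mathcal O_-$, by connectedness. This will complete the proof of Theorem~\ref{th:2}.

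\begin{proposition}\label{pr:lip}
If $\epsilon_1$ is small, any two threshold data $Y+\theta\ee$ and $Y'+\theta'\ee$ satisfy
\[
|\theta-\theta'|\lesssim\|Y-Y'\| .
\]
\end{proposition}

We need a Liouville property. Set $\rho=\log r$ and $W=(\rho,\phi,\sigma)$. System \eqref{wave} reads
\begin{equation}\label{system}
\begin{gathered}
\rho_{uv}=-2\rho_u\rho_v-e^{2\sigma-2\rho},\qquad\phi_{uv}=-\rho_u\phi_v-\rho_v\phi_u,\\
\sigma_{uv}=\rho_u\rho_v+\phi_u\phi_v+e^{2\sigma-2\rho}.
\end{gathered}
\end{equation}
Its linearization at the wormhole has the form
\begin{equation}\label{lin}
Z_{tt}=\mathcal LZ:=Z_{xx}+P_1(x)Z_x+P_0(x)Z,\qquad Z=(Z^\rho,Z^\phi,Z^\sigma),
\end{equation}
where $P_0$ and $P_1$ are smooth matrices tending to zero at infinity.

\begin{lemma}\label{le:liouville}
There is $\gamma\in(0,\nu/(10L))$ with the following property. Let $Z\in C^0\cap H^1_{\rm loc}$ solve \eqref{lin} for $t<t_\infty$, with $|Z|\le Ce^{\gamma t}$. If $t_\infty=\infty$, or if $Z^\rho-sZ^\phi$ is constant, then $Z=0$.
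\end{lemma}

\begin{proof}
For $\operatorname{Re}z>0$, the operator $z^2-\mathcal L\colon C^2_b(\RR)\to C_b(\RR)$ is a compact perturbation of the isomorphism $z^2-\partial_x^2$. It is invertible for large real $z$. By the analytic Fredholm theorem, it is invertible outside a discrete set. Choose $\gamma$ so that the line $\operatorname{Re}z=\gamma$ avoids this set.

Let $t_\infty=\infty$. After mollification in $t$, equation \eqref{lin} shows that $e^{-\gamma t}Z$ is bounded with values in $C^2_b$. Its Fourier transform in $t$ is a distribution annihilated by the smooth invertible family $(\gamma+i\xi)^2-\mathcal L$, and so it is zero.

Now let $Z^\rho-sZ^\phi$ be constant. Letting $t\to-\infty$, we see that the constant is zero. On the wormhole, $r^2\rho_x=s$ and $r^2\phi_x=1$, and the second component of \eqref{lin} can be written
\[
(r_\mu^2Z^\phi)_{uv}=2(Z^\rho-sZ^\phi)_x=0 .
\]
Apply the parallelogram identity on $[u-n,u]\times[v-n,v]$ and let $n\to\infty$. This gives $Z^\phi=0$, hence $Z^\rho=0$. The first component of \eqref{lin} then gives $Z^\sigma=0$.
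\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lip}]
Suppose not. Then there is a sequence of pairs of threshold data $U_0\neq U_0'$, of norms at most $\epsilon\to0$, such that
\[
(U_0'-U_0)/\kappa\to\ee\quad\text{in }\XX,\qquad\kappa:=\theta'-\theta>0 .
\]
We omit the index and pass to subsequences freely. Let $W,W'$ be the two solutions, each in its normalized coordinates. A check denotes a difference, so that $\check W=W'-W$. Let $\mathfrak b(t)$ be the radius of the first solution at the point of $\Gamma$ where $u+v=t$, and set
\[
\Omega(t)=\exp\Big(\gamma\int_0^t\frac{dt}{\mathfrak b}\Big).
\]
By Theorem~\ref{th:1}, both solutions are $C\epsilon$-close for all time. So $\log\mathfrak b$ varies by $O(\epsilon)$ over a time $\mathfrak b$. It follows that $\Omega\to\infty$ and that
\begin{equation}\label{weights}
\int_0^t\Omega^i\,\mathfrak b^{-j}\lesssim\Omega^i\,\mathfrak b^{1-j}\qquad(i=1,2,\quad0\le j\le4).
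\end{equation}
In particular $1+t\lesssim\mathfrak b\Omega$. Also, $r\gtrsim\mathfrak b(t)$ by \eqref{geom}.

Let $t_1\le\infty$ be maximal such that $|\check W|\le\epsilon^{1/2}$ for $t\le t_1$. By Lemma~\ref{le:cauchy}, $t_1\to\infty$. Define
\[
\NN=\max\Big(\kappa,\ \sup_{t\le t_1}\frac{|\check W|}\Omega\Big).
\]

\emph{Bounds on derivatives.} There is a function $g_0\geq0$, bounded in $L^2(0,\infty)$ along the sequence, such that on $u=0$ both solutions satisfy $|r\phi_v|\le g_0(v)$, and the difference of $r\phi_v$ is at most $\kappa g_0(v)$. We may assume the same on $v=0$. On the null line through a point of $\Gamma$ of radius $b$, we have $|r_{uv}|\lesssim b/(b+d)^2$, where $d$ is the coordinate distance to that point. So the second equation of \eqref{wave} gives $|r\phi_v|\lesssim1+g_0(v)$ everywhere, for both solutions.

We now integrate the differences of the three equations \eqref{wave} from the initial rays, in the region $t\le t_1$, and use \eqref{weights}. The difference of $rr_v$ is $O(\kappa(1+t)+\NN\mathfrak b\Omega)$. Hence $|d\check r|\lesssim\NN\Omega$ and $|\check r_{uv}|\lesssim\NN\Omega/\mathfrak b$. The second equation then gives $|\check\phi_v|\lesssim\NN\Omega(1+g_0(v))/\mathfrak b$. The third gives
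\[
|\check\sigma_{uv}|\lesssim\NN\Omega\,\mathfrak b^{-2}(1+g_0(u))(1+g_0(v)).
\]
Since $\check\sigma=0$ on the initial rays, we conclude that
\begin{equation}\label{deriv}
\mathfrak b\,|\check W_v|\lesssim\NN\Omega\,(1+g_0(v)),\qquad\mathfrak b\,|\check W_u|\lesssim\NN\Omega\,(1+g_0(u)).
\end{equation}

\emph{The ratio $\NN/\kappa$ is bounded.} Suppose that it tends to infinity. The supremum defining $\NN$ is then attained at a point $p_*$, at a time $t_*$, and $t_*\to\infty$ by Lemma~\ref{le:cauchy}. Put $b_*=\mathfrak b(t_*)$, so that $t_*/b_*\to\infty$. Extend $\check W$ outside the quadrant by $\check W(\max(u,0),\max(v,0))$, which is $O(\kappa)$ there. By \eqref{deriv}, the functions
\[
\frac{\check W(p_*+b_*\,\cdot\,)}{\NN\Omega(t_*)}
\]
are locally equicontinuous and bounded in $H^1_{\rm loc}$. They converge to a function $Z$, continuous on $t\le t_\infty:=\lim(t_1-t_*)/b_*\in[0,\infty]$, with
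\[
|Z|\le e^{\gamma t},\qquad|Z(0)|=1 .
\]

If $r(p_*)/b_*\to\infty$, the coefficients of the rescaled difference of \eqref{system} tend to zero in $L^2_{\rm loc}$. Then $Z_{uv}=0$, and the parallelogram identity gives $Z=0$, a contradiction.

Otherwise $p_*$ stays within $O(b_*)$ of $\Gamma$. By Lemmas~\ref{le:cauchy} and~\ref{le:coord}, the rescaled solution $W$ converges to a translate of the wormhole, locally uniformly, and $d\rho,d\phi$ converge in $L^2_{\rm loc}$. The same holds for $W'$, by \eqref{deriv} and $\NN\Omega(t_*)\le\epsilon^{1/2}$. So $Z$ solves \eqref{lin}, up to a translation in $x$. If $t_\infty=\infty$, this contradicts Lemma~\ref{le:liouville}.

If $t_\infty<\infty$, then $|\check W|$ reaches $\epsilon^{1/2}$ at time $t_1$, and hence $\NN\Omega(t_*)\gtrsim\epsilon^{1/2}$. Define $H$ by $H(\phi_\mu(s))=\log r_\mu(s)$, so that $H'(\phi_\mu(s))=s$. On compact sets in the rescaled variables, both scalar fields stay away from $\phi_\pm$. These sets are therefore at bounded rescaled distance from the throats of both solutions. As both solutions are $C\epsilon$-close, $\rho-H(\phi)$ is constant up to $O(\epsilon)$ on such a set, for each of them. Divide the difference by $\NN\Omega(t_*)\gg\epsilon$. In the limit, $Z^\rho-sZ^\phi$ is constant, which again contradicts Lemma~\ref{le:liouville}.

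\emph{Conclusion.} We have shown that $|\check W|\lesssim\kappa\Omega$ for $t\le t_1$. By \eqref{deriv}, $\check W/\kappa$ converges locally uniformly in the quadrant to a solution $Z$ of \eqref{lin} with $|Z|\lesssim e^{\gamma t}$. The values of $Z$ on the initial rays are the derivative of the data at $0$ in the direction $\ee$.

Now consider the solution with data $\theta\ee$, as $\theta\to0^+$. By Lemma~\ref{le:cauchy} and uniqueness for the linear characteristic problem, it differs from the wormhole by $\theta Z+o(\theta)$ on compact sets. Integrating the first equation of \eqref{wave} gives the corresponding bound $O(\theta e^{\gamma t})+o(\theta)$ for the difference of $dr$. Take $u_0=0$ in Lemma~\ref{le:sign}~(ii), so that $u_n\to5Ln$ as $\theta\to0$. By \eqref{localbeta},
\[
\limsup_{\theta\to0}\frac{|\beta(u_n)|}\theta\lesssim e^{10L\gamma n}.
\]
On the other hand $-E(0)\sim\theta^2$, so \eqref{coer} and \eqref{growth} give
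\[
\liminf_{\theta\to0}\frac{|\beta(u_n)|}\theta\gtrsim e^{\nu n}.
\]
The constants do not depend on $n$, and $10L\gamma<\nu$. This is a contradiction for large $n$.
\end{proof}

\end{document}
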